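# Justification of Koiter's nonlinear model for heterogeneous shells of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare three-dimensional nonlinear elasticity in a shell of thickness $\varepsilon$ with Koiter's nonlinear shell model. The material may be homogeneous, laminated, or periodic at the scale of the thickness. We show that every configuration of either model with strains at most $\delta$ is close to a configuration of the other whose energy is at most $1+C(\varepsilon+\delta)^{1/4}$ times larger. Nothing is assumed on the curvature, the size of the rotations, the wavelength of the deformation or the scaling of the energy. We deduce error estimates for minimal energies and for the two-scale expansion of the strain. The smallness of the strains is automatic when the energy per unit thickness is $o(\varepsilon^2)$, and the two models then have the same $\Gamma$-limits. The proof tests the nonlinear strain against equilibrated periodic stresses, after a smoothing of the midsurface that commutes with rigid motions.

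## 1 Introduction

This article deals with thin shells in geometrically nonlinear elasticity. A shell of thickness $\varepsilon$ and midsurface $\varphi(\omega)$ can be described by its three-dimensional elastic energy per unit thickness, $\mathcal I(u)$. It can also be described by Koiter's energy
$$
\mathcal J(\psi)=\frac12\int_\omega K\,E(\psi)\cdot E(\psi),\qquad E(\psi)=\Big(\tfrac12\big(a(\psi)-a(\varphi)\big),\ \varepsilon\big(b(\psi)-b(\varphi)\big)\Big),\tag{1.1}
$$
where $\psi$ is the deformed midsurface and $a$, $b$ are the two fundamental forms. Koiter [18] proposed (1.1) for deformations with small strains but possibly large displacements and rotations. We ask whether the smallness of the strains is enough for $\mathcal J$ to approximate $\mathcal I$.

The linearized version of this question has been much studied. Ciarlet and Lods [5] showed that both models have the same limits. Error estimates for totally clamped shells are due to Lods and Mardare [23] and to Dauge and Faou [7].

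In the nonlinear case, the support for (1.1) consists of John's interior estimates [17] and of formal derivations [6, 24]. We refer to [13] for recent models of the same family. Rigorous derivations mostly proceed by $\Gamma$-convergence, at a prescribed energy scale $\mathcal I\sim\varepsilon^\beta$. They give membrane theory for $\beta=0$ [19], bending theory for $\beta=2$ [10], and von Kármán and linear theories for $\beta\ge4$ [20, 14]. For $2<\beta<4$, results are known for special classes of surfaces, such as elliptic ones [21], and a general hierarchy is conjectured in [22]. Periodic shells are studied in [15, 16]. None of these limits is (1.1), which still contains $\varepsilon$. The closest earlier result we know is that of Blanchard and Griso [1]. They introduce another two-dimensional model containing the thickness, and show that its rescaled minimum has the same limit as the three-dimensional infimum. To our knowledge, no estimate between $\mathcal I$ and (1.1), uniform over geometries and energy scales, has been proved, even for homogeneous isotropic materials.

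Theorem 2.1 below is such an estimate. It is a quantitative $\Gamma$-equivalence in the spirit of [2]. Among its consequences, it reduces the computation of the $\Gamma$-limits for all $\beta>2$ to a two-dimensional problem.

Our starting point is the work of Ehrlacher, Lebée, Legoll and Lesage [9] on linear periodic plates. Their key estimate [9, Lemma 3.9], proved in dimension two by means of potentials, concerns an equilibrated periodic stress with zero resultant and zero moment. It says that such a stress does almost no work on any strain. Following Destuynder [8], they then argue with equilibrated stresses, and thereby avoid building a test function for the plate equation. We prove a version of their estimate for the nonlinear strain of a three-dimensional shell (Lemma 3.6). Combined with convex duality, it bounds the energy from below without any equilibrium equation for $u$. This matters because no such equation is available under our assumptions.

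The second ingredient replaces the usual hypothesis of a long wavelength. We first extract a midsurface from $u$ by gluing local rigid motions, as in [11, 12]. We then smooth it in such a way that its nonlinear strain is, up to a small error, an average of the former one (Lemma 3.4).

The result has some limitations. At energies of order $\varepsilon^2$ or larger, the smallness of the strains remains a hypothesis, which we do not verify for minimizers. We work in a single chart, so closed shells are not treated. As in [9], the correctors are assumed to be Lipschitz continuous. We do not claim that the exponent $1/4$ is optimal.

Section 2 introduces the two models and states the results. Section 3 contains the construction of the midsurface and the estimate on equilibrated stresses. Theorem 2.1 is proved in Section 4 and its corollaries in Section 5. Appendix A lists the classical inequalities that we use.

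## 2 The shell problem

We set $T=(-\frac12,\frac12)$ and $\mathcal Y=(0,1)^2\times T$. Periodicity always refers to the variable $y\in\mathbb R^2$ and to the lattice $\mathbb Z^2$. We write $\|\cdot\|_p$ for $L^p$ norms, and $\nabla^\varepsilon=(\partial_1,\partial_2,\varepsilon^{-1}\partial_z)$. The constants $c,C>0$ depend only on the geometry and on the material.

### 2.1 Definition of the three-dimensional problem

Let $\omega\subset\mathbb R^2$ be a bounded, connected, Lipschitz open set, and let $\Omega=\omega\times T$. The shell is held on a part $\Gamma_0$ of $\partial\omega$, possibly empty, which satisfies the following condition.

**(B)** There is a bounded, connected, Lipschitz open set $\hat\omega\supset\omega$ with $\Gamma_0=\hat\omega\cap\partial\omega$. The set $\hat\omega\setminus\omega$ has finitely many components, at positive distances from each other. There is $c_0\in(0,1)$ such that each $x_0\in\overline\omega$ admits a unit vector $\nu$ with the following property. For all $x\in\overline\omega\cap B(x_0,c_0)$, $\xi\in B(\nu,c_0)$ and $0<t<c_0$, we have $x+t\xi\in\hat\omega$, and $x+t\xi\notin\overline\omega$ if $x\in\Gamma_0$.

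Condition (B) holds whenever $\Gamma_0$ is a union of components of $\partial\omega$. It also holds for piecewise $C^1$ boundaries on which finitely many held and free arcs meet at convex corners. It is close to the notion of creased domain of [3].

For an immersion $\psi$ with unit normal $n(\psi)$, directed along $\partial_1\psi\wedge\partial_2\psi$, we set
$$
a(\psi)=\nabla\psi^T\nabla\psi,\qquad b(\psi)=\nabla^2\psi\cdot n(\psi),\qquad P(\psi)=\big(\partial_1\psi\,|\,\partial_2\psi\,|\,n(\psi)\big),\qquad u_\psi=\psi+\varepsilon z\,n(\psi).
$$
The reference midsurface $\varphi$ is a smooth immersion of a neighbourhood of the closure of $\hat\omega$ into $\mathbb R^3$. The reference configuration is $\Phi=u_\varphi$.

A rigid motion is a map $X\mapsto X_0+QX$ with $Q\in SO(3)$. On each component of $\hat\omega\setminus\omega$ we prescribe an arbitrary rigid motion, denoted by $\mathsf r$. Clamping corresponds to $\mathsf r=\mathrm{id}$. The admissible deformations are
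$$
\mathcal V=\{u\in H^1(\Omega)^3:\ u=\mathsf r\circ\Phi\text{ on }\Gamma_0\times T\}.
$$
For $u\in\mathcal V$, we define $\bar u=\int_Tu\,dz$, $F=\nabla^\varepsilon u\,(\nabla^\varepsilon\Phi)^{-1}$ and
$$
d(u)=\operatorname{dist}(F,SO(3)),\qquad G(u)=\tfrac12\big((\nabla^\varepsilon u)^T\nabla^\varepsilon u-(\nabla^\varepsilon\Phi)^T\nabla^\varepsilon\Phi\big).
$$

The stored energy $W(x,y,z,F)\in[0,\infty]$ is a Borel function, periodic in $y$. With $S=\frac12(F^TF-\mathrm{Id})$, we assume that
$$
W\ge c\operatorname{dist}^2(F,SO(3)),\qquad \big|W-\tfrac12\mathbb C(x,y,z)S:S\big|\le C|S|^3\ \text{ if }\operatorname{dist}(F,SO(3))\le c.
$$
The tensor $\mathbb C$ is symmetric, bounded, uniformly coercive, periodic in $y$ and Lipschitz in $x$. The energy is
$$
\mathcal I(u)=\int_\Omega w(u),\qquad w(u)=W(x,x/\varepsilon,z,F)\det\nabla^\varepsilon\Phi .
$$
Define the symmetric tensor $A(x,y,z)$ by $AG:G=\det P(\varphi)\ \mathbb CS:S$, where $S=P(\varphi)^{-T}GP(\varphi)^{-1}$. For small $\varepsilon$, we then have
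$$
w\ge c\,d^2,\qquad |G|\le C(d+d^2),\qquad \big|w-\tfrac12A(x,x/\varepsilon,z)G:G\big|\le C(\varepsilon+|G|)|G|^2\ \text{ if }d\le c.\tag{2.1}
$$

### 2.2 The homogenized Koiter model

Let $\mathbb E$ be the space of pairs $E=(\gamma,\kappa)$ of symmetric $2\times2$ matrices. We denote by $\iota E$ the matrix $\gamma-z\kappa$, completed by a zero third row and column. A periodic symmetric field $\Sigma\in L^2(\mathcal Y)^{3\times3}$ is called *equilibrated* if
$$
\int_{\mathcal Y}\Sigma:\nabla v=0\quad\text{for all periodic }v\in H^1(\mathcal Y)^3.\tag{2.2}
$$
Its resultant $\overline\Sigma\in\mathbb E$ is defined by $\overline\Sigma\cdot E=\int_{\mathcal Y}\Sigma:\iota E$.

The cell problem is that of Caillerie [4]. For $x\in\overline\omega$ and $E\in\mathbb E$, the corrector $\chi(x,\cdot)E\in H^1(\mathcal Y)^3$ is the periodic field of zero mean such that
$$
A(x,\cdot)\,\mathcal E(x,\cdot)E\ \text{ is equilibrated},\qquad\text{where }\ \mathcal E(x,\cdot)E=\iota E+\operatorname{sym}\nabla_{y,z}\big(\chi(x,\cdot)E\big).
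$$
The resultant of this stress is $K(x)E$, and $KE\cdot E=\int_{\mathcal Y}A\mathcal EE:\mathcal EE$. The tensor $K$ is symmetric and Lipschitz. It is uniformly coercive, because the in-plane block of $\mathcal EE$ has mean $\gamma-z\kappa$ with respect to $y$.

We assume that $x\mapsto\chi(x,\cdot)$ is Lipschitz with values in $W^{1,\infty}(\mathcal Y)$. This always holds if $\mathbb C$ does not depend on $y$, since $\partial_z\chi$ then solves an algebraic system. By Schauder theory, it also holds if $\mathbb C$ is Lipschitz in $x$ with values in a Hölder space. We write $\mathcal E^\varepsilon(x,z)=\mathcal E(x,x/\varepsilon,z)$.

The energy $\mathcal J$ is given by (1.1), with $E(\psi)=(\gamma(\psi),\kappa(\psi))$, on the set
$$
\mathcal A=\big\{\psi\in H^2(\omega)^3:\ \tfrac12a(\varphi)\le a(\psi)\le2a(\varphi),\ \ u_\psi\in\mathcal V\big\}.
$$
The bounds on $a(\psi)$ exclude degenerate metrics. For a homogeneous isotropic material, $KE\cdot E=\sqrt{\det a(\varphi)}\,(\mathbb K\gamma:\gamma+\frac1{12}\mathbb K\kappa:\kappa)$, where $\mathbb K$ is the plane stress tensor. In that case, $\mathcal J$ is exactly Koiter's energy.

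### 2.3 Main results

We measure strains by their quadratic means at the scale of the thickness:
$$
[u]=\sup_x\ \varepsilon^{-1}\|d(u)\|_{L^2((\omega\cap B(x,\varepsilon))\times T)},\qquad [\psi]=\sup_x\ \varepsilon^{-1}\|E(\psi)\|_{L^2(\omega\cap B(x,\varepsilon))}.
$$
These amplitudes are bounded by the corresponding $L^\infty$ norms, up to a constant. They also satisfy
$$
[u]\le C\varepsilon^{-1}\mathcal I(u)^{1/2},\qquad[\psi]\le C\varepsilon^{-1}\mathcal J(\psi)^{1/2}.\tag{2.3}
$$
Let $\Theta(S)=|S|^2/(1+|S|)$, which is a convex function.

**Theorem 2.1.** *There are constants $c,C>0$ such that the following holds whenever $\varepsilon,\delta>0$ and $\varepsilon+\delta\le c$. Set $\theta=(\varepsilon+\delta)^{1/4}$.*

*(i) For every $u\in\mathcal V$ with $[u]\le\delta$, there is a smooth $\psi\in\mathcal A$ with $\|E(\psi)\|_\infty\le C\delta$ such that*
$$
\mathcal J(\psi)+c\int_\Omega\Theta\big(G(u)-\mathcal E^\varepsilon\,\mathcal SE(\psi)\big)\le(1+C\theta)\,\mathcal I(u).\tag{2.4}
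$$
*Here $\mathcal S$ is a local averaging operator of range $2\varepsilon/\theta$, independent of $u$ and defined in (4.3).*

*(ii) For every $\psi\in\mathcal A$ with $[\psi]\le\delta$, there is a Lipschitz $u\in\mathcal V$ with $\|d(u)\|_\infty\le C\delta$ such that*
$$
\mathcal I(u)\le(1+C\theta)\,\mathcal J(\psi).\tag{2.5}
$$

*In both cases, if $\Lambda$ denotes the energy of the given configuration,*
$$
\|\bar u-\psi\|_2\le C\varepsilon^{1/4}\Lambda^{1/2},\qquad\|\nabla(\bar u-\psi)\|_2\le C\varepsilon^{-1/4}\Lambda^{1/2}.\tag{2.6}
$$

Some smallness of the strains is necessary, since $\mathcal J$ only depends on the quadratic part of $W$.

Our first corollary concerns shells deformed by rigid motions of their edges, such as a compressed or twisted cylinder. It makes no assumption on the minimizing sequences.

**Corollary 2.2.** *Let $\mathcal M=\min(\inf_{\mathcal V}\mathcal I,\inf_{\mathcal A}\mathcal J)$. If $\varepsilon+\varepsilon^{-1}\mathcal M^{1/2}\le c$, then*
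$$
\Big|\inf_{\mathcal V}\mathcal I-\inf_{\mathcal A}\mathcal J\Big|\le C\big(\varepsilon+\varepsilon^{-1}\mathcal M^{1/2}\big)^{1/4}\mathcal M .
$$

For a dead load $f\in L^2(\omega)^3$, set
$$
\mathcal I_f(u)=\mathcal I(u)-\int_\omega f\cdot(\bar u-\varphi),\qquad\mathcal J_f(\psi)=\mathcal J(\psi)-\int_\omega f\cdot(\psi-\varphi).
$$

**Corollary 2.3.** *Let $\varepsilon,\delta,\theta$ be as in Theorem 2.1. Assume that $\mathcal I_f$ and $\mathcal J_f$ have minimizing sequences with amplitude at most $\delta$ and elastic energy at most $\Lambda$. Set $\Delta=\theta(\Lambda+\|f\|_2^2)$. Then*
$$
|\inf\mathcal I_f-\inf\mathcal J_f|\le C\Delta .
$$
*If $[u]\le\delta$, $\mathcal I(u)\le\Lambda$ and $\mathcal I_f(u)\le\inf\mathcal I_f+\Delta$, the surface $\psi$ of Theorem 2.1(i) satisfies*
$$
\mathcal J_f(\psi)\le\inf\mathcal J_f+C\Delta,\qquad\int_\Omega\Theta\big(G(u)-\mathcal E^\varepsilon\,\mathcal SE(\psi)\big)\le C\Delta .
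$$
*If $\Gamma_0\ne\emptyset$, $\mathsf r=\mathrm{id}$ and $\|f\|_2\le c\,\delta\varepsilon^2$, the assumption holds with $\Lambda=\max(|\inf\mathcal I_{2f}|,|\inf\mathcal J_{2f}|)$.*

**Corollary 2.4.** *Let $e_\varepsilon,\tau_\varepsilon>0$ satisfy $e_\varepsilon=o(\varepsilon^2)$ and $\varepsilon^{1/4}e_\varepsilon^{1/2}=o(\tau_\varepsilon)$. Consider the functionals*
$$
v\mapsto e_\varepsilon^{-1}\inf\{\mathcal I(u):\ u\in\mathcal V,\ \bar u=\varphi+\tau_\varepsilon v\}\qquad\text{and}\qquad v\mapsto e_\varepsilon^{-1}\mathcal J(\varphi+\tau_\varepsilon v),
$$
*equal to $+\infty$ where they are not defined. They have the same lower and upper $\Gamma$-limits in $L^2(\omega)^3$. The same is true in $H^1(\omega)^3$ if $\varepsilon^{-1/4}e_\varepsilon^{1/2}=o(\tau_\varepsilon)$.*

This covers the scalings $e_\varepsilon=\varepsilon^\beta$, $\tau_\varepsilon=\varepsilon^{\beta/2-1}$ of [20, 21, 22] for every $\beta>2$. In $L^2$, it also covers the membrane scaling $\tau_\varepsilon=e_\varepsilon^{1/2}$.

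## 3 Preliminary ingredients

### 3.1 Two pointwise estimates

Recall that $E(\psi)$, $G(u)$ and $d(u)$ are unchanged by superposed rigid motions.

**Lemma 3.1.** *If $\psi\in H^2$ and $\frac12a(\varphi)\le a(\psi)\le2a(\varphi)$, then, with $E=E(\psi)$,*
$$
d(u_\psi)\le C|E|,\qquad|G(u_\psi)-\iota E|\le C(\varepsilon+|E|)|E|,\qquad|\nabla^\varepsilon u_\psi-P(\psi)|\le C(\varepsilon+|E|).
$$

*Proof.* Let $s(\psi)=a(\psi)^{-1}b(\psi)$, so that $\varepsilon|s(\psi)-s(\varphi)|\le C|E|$. Weingarten's formula gives
$$
\nabla^\varepsilon u_\psi=P(\psi)\operatorname{diag}\big(\mathrm{Id}-\varepsilon z\,s(\psi),\,1\big).
$$
This yields the third bound. The matrix $P(\psi)P(\varphi)^{-1}$ has a positive determinant, so it lies within $C|\gamma(\psi)|$ of $SO(3)$. This yields the first bound. Finally, $(\nabla^\varepsilon u_\psi)^T\nabla^\varepsilon u_\psi=\operatorname{diag}(a-2\varepsilon zb+\varepsilon^2z^2ba^{-1}b,\,1)$, with $a=a(\psi)$ and $b=b(\psi)$. Subtracting the same identity for $\varphi$ gives the second bound. ∎

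**Lemma 3.2.** *Fix a point $x_*$. For a displacement $\zeta$, let $\zeta'=\nabla\varphi(x_*)^T\zeta$ and $\zeta_3=n(\varphi)(x_*)\cdot\zeta$. At any point $x$ where $|\nabla\zeta|\le c$, we have*
$$
|\gamma(\varphi+\zeta)-\operatorname{sym}\nabla\zeta'|\le C\big(|x-x_*|+|\nabla\zeta|\big)|\nabla\zeta|,\tag{3.1}
$$
$$
|\kappa(\varphi+\zeta)-\varepsilon\nabla^2\zeta_3|\le C\big(|x-x_*|+|\nabla\zeta|\big)\,\varepsilon|\nabla^2\zeta|+C\varepsilon|\nabla\zeta|.\tag{3.2}
$$

*Proof.* We use $|n(\varphi+\zeta)-n(\varphi)|\le C|\nabla\zeta|$ and the identities
$$
\gamma(\varphi+\zeta)=\operatorname{sym}(\nabla\varphi^T\nabla\zeta)+\tfrac12\nabla\zeta^T\nabla\zeta,\tag{3.3}
$$
$$
b(\varphi+\zeta)-b(\varphi)=\nabla^2\zeta\cdot n(\varphi+\zeta)+\nabla^2\varphi\cdot\big(n(\varphi+\zeta)-n(\varphi)\big).\qquad∎
$$

### 3.2 Scales and conventions

For the rest of Section 3, we fix $u\in\mathcal V$ with $[u]\le\delta$, and a number $\mathcal N\ge\|d(u)\|_2$. We extend $u$ by $\mathsf r\circ\Phi$ to a function of $H^1(\hat\omega\times T)^3$. The fields $d(u)$, $G(u)$ and $w(u)$ vanish outside $\Omega$. We introduce two lengths,
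$$
R=\varepsilon/\theta\le\theta^3,\qquad L=\varepsilon/\theta^2\le\theta^2,\qquad\text{so that}\qquad\varepsilon/R=R/L=\theta .\tag{3.4}
$$
The letters $\mathfrak e$ and $\mathfrak r$ denote nonnegative functions of $x$, which may change from line to line, such that
$$
\|\mathfrak e\|_\infty+\|\mathfrak r\|_\infty\le C\delta,\qquad\|\mathfrak e\|_2\le C\mathcal N,\qquad\|\mathfrak r\|_2\le C\theta\mathcal N .
$$
With this convention, $\mathfrak e^2\le\theta^4\mathfrak e$ and $\theta\mathfrak e\le\mathfrak r$.

We use two further rules. First, averages of translates of $\mathfrak e$, and quadratic means of $\mathfrak e$ over balls, are again of type $\mathfrak e$. Second, suppose that sets $D_j$ have bounded overlap and that $\|f_j\|_{L^p(D_j)}\le\|\mathfrak e\|_{L^p(D_j)}$ for $p=2,\infty$. Then $\sum_j1_{D_j}|f_j|$ is of type $\mathfrak e$.

The neighbourhoods $D(x,\ell)\subset\hat\omega$ used below are described in Appendix A.

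### 3.3 A midsurface at the scale of the thickness

**Lemma 3.3.** *There is a smooth immersion $\psi^0$ of $\hat\omega$ such that the matrix field $\mathsf Q=P(\psi^0)P(\varphi)^{-1}$ and the remainder $v=u-u_{\psi^0}$ satisfy*
$$
\operatorname{dist}(\mathsf Q,SO(3))+\varepsilon|\nabla\mathsf Q|+|E(\psi^0)|\le\mathfrak e,\tag{3.5}
$$
$$
\int_{(\hat\omega\cap B(x,\varepsilon))\times T}\big(\varepsilon^{-2}|v|^2+|\nabla^\varepsilon v|^2\big)\le\varepsilon^2\,\mathfrak e(x)^2\qquad\text{for }x\in\hat\omega.\tag{3.6}
$$
*Moreover, $\psi^0=\mathsf r\circ\varphi$ at distance larger than $C\varepsilon$ from $\omega$.*

*Proof.* Take a maximal $\varepsilon/2$-separated family $(p_l)$ in $\hat\omega$. Let $(\beta_l)$ be a partition of unity on $\hat\omega$ subordinate to the balls $B(p_l,\varepsilon)$, with $|\nabla^i\beta_l|\le C\varepsilon^{-i}$ for $i\le2$. Set $U_l=D(p_l,4\varepsilon)\times T$ and $d_l=\varepsilon^{-1}\|d(u)\|_{L^2(U_l)}\le C\delta$.

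By (A.1) on $\Phi(U_l)$ and Poincaré's inequality, there is a rigid motion $r_l$, with rotation $O_l$, such that
$$
\varepsilon^{-1}\|u-r_l\circ\Phi\|_{L^2(U_l)}+\|\nabla^\varepsilon(u-r_l\circ\Phi)\|_{L^2(U_l)}\le C\varepsilon\,d_l .\tag{3.7}
$$
If $|p_l-p_{l'}|\le2\varepsilon$, then $U_l\cap U_{l'}$ has measure at least $c\varepsilon^2$. Therefore
$$
|O_l-O_{l'}|+\varepsilon^{-1}|r_l\circ\varphi-r_{l'}\circ\varphi|\le C(d_l+d_{l'})\quad\text{on }\hat\omega\cap B(p_l,\varepsilon).\tag{3.8}
$$
Define $\psi^0=\sum_l\beta_l\,r_l\circ\varphi$. On $\hat\omega\cap B(p_l,\varepsilon)$, we have $\psi^0-r_l\circ\varphi=\sum_{l'}\beta_{l'}(r_{l'}-r_l)\circ\varphi$. Hence
$$
\varepsilon^{i-1}|\nabla^i(\psi^0-r_l\circ\varphi)|\le\mathfrak e\qquad\text{for }i=0,1,2.
$$
So $\psi^0$ is an immersion, and $n(\psi^0)-O_l\,n(\varphi)$ and $\varepsilon$ times its gradient are bounded by $\mathfrak e$. Together with Lemma 3.2 and (3.7), this gives (3.5) and (3.6). Finally, (3.7) forces $r_l=\mathsf r$ when $U_l$ does not meet $\Omega$. ∎

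We record how $\psi^0$ compares with a single rotation. Let $D\subset\hat\omega$ be a ball of radius comparable to $\ell$ or a set $D(x,\ell)$, with $\varepsilon\le\ell\le4L$. Let $Q$ be a rotation nearest to the mean of $\mathsf Q$ over $D$. Poincaré's inequality and (3.5) give
$$
\|\mathsf Q-Q\|_{L^p(D)}\le(\ell/\varepsilon)\,\|\mathfrak e\|_{L^p(D)},\qquad p=2,\infty.\tag{3.9}
$$
The same bound holds if, instead, $\mathsf Q=Q$ on a ball of radius $c\ell$ contained in $D$. The displacement $\zeta=Q^T\psi^0-\varphi$ satisfies $\nabla\zeta=(Q^T\mathsf Q-\mathrm{Id})\nabla\varphi$, so that
$$
|\nabla\zeta|\le C|\mathsf Q-Q|,\qquad\varepsilon|\nabla^2\zeta|\le\mathfrak e+C\varepsilon|\mathsf Q-Q|.\tag{3.10}
$$

### 3.4 Smoothing of the midsurface

Choose points $x_j\in\overline\omega$ and functions $\phi_j\in C_c^\infty(B(x_j,L))$ with $\phi_j\ge0$ and $|\nabla^i\phi_j|\le CL^{-i}$ for $i\le2$. We require that $\sum_j\phi_j=1$ near $\overline\omega$, that $\sum_j\phi_j\le1$ on $\mathbb R^2$, and that the sets $D_j=D(x_j,4L)$ have bounded overlap. Let $\nu_j$ be the vector given by (B) at $x_j$.

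Fix $\eta\in C_c^\infty(B(0,c_0/2))$ with $\eta\ge0$ and $\int\eta=1$. Set
$$
\eta_j(\xi)=R^{-2}\eta(\xi/R-\nu_j),\qquad\eta_j\star g(x)=\int\eta_j(\xi)\,g(x+\xi)\,d\xi,\qquad k(x,x')=\sum_j\phi_j(x)\,\eta_j(x'-x).
$$
For $x\in\omega\cap B(x_j,L)$ and $\xi\in\operatorname{supp}\eta_j$, condition (B) shows that the segment $[x,x+\xi]$ lies in $D_j$. Since $|\phi_j(x)-\phi_j(x')|\le C\theta$ when $|x-x'|\le2R$, we have
$$
\int k(x,x')\,dx'=1\quad\text{for }x\in\omega,\qquad m(x'):=\int_\omega k(x,x')\,dx\le1+C\theta .\tag{3.11}
$$

We now attach a rotation $Q_j$ to each patch.

- If $B(x_j,2L)$ meets $\Gamma_0$, then $Q_j$ is the rotation part of the corresponding $\mathsf r$. By (B) and Lemma 3.3, $\mathsf Q=Q_j$ on a ball of radius $cL$ contained in $D_j$.
- Otherwise, $Q_j$ is a rotation nearest to the mean of $\mathsf Q$ over $D_j$. The mean of $Q_j^T\mathsf Q$ over $D_j$ is then a symmetric matrix.

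With $\zeta_j=Q_j^T\psi^0-\varphi$, we define on $\overline\omega$
$$
\psi_j=Q_j(\varphi+\eta_j\star\zeta_j),\qquad\psi^\sharp=\sum_j\phi_j\psi_j,\qquad\widetilde E(x)=\int k(x,x')\,E(\psi^0)(x')\,dx' .
$$

**Lemma 3.4.** *The map $\psi^\sharp$ is smooth and belongs to $\mathcal A$. Near $\Gamma_0$, we have $\psi^\sharp=\mathsf r\circ\varphi$ and $\widetilde E=0$. On $\omega$,*
$$
|E(\psi^\sharp)-\widetilde E|\le\mathfrak r,\qquad|\widetilde E|+R|\nabla\widetilde E|\le\mathfrak e,\tag{3.12}
$$
$$
|\psi^\sharp-\psi^0|\le\varepsilon\theta^{-3}\mathfrak e,\qquad|\nabla(\psi^\sharp-\psi^0)|\le\theta^{-1}\mathfrak e,\qquad\varepsilon|\nabla^2\psi^\sharp|\le C\theta^4.\tag{3.13}
$$

*Proof.* The second bound in (3.12) follows from (3.5) and the definition of $k$. We prove the other claims in four steps.

**Step 1: bounds on a patch.** By (3.9) and (3.10), we have on $D_j$
$$
\theta^2|\mathsf Q-Q_j|+\theta^2|\nabla\zeta_j|+\varepsilon|\nabla^2\zeta_j|\le\mathfrak e,\qquad\text{and in particular}\qquad|\nabla\zeta_j|\le C\theta^2.\tag{3.14}
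$$
The tangential component $\zeta_j'=\nabla\varphi(x_j)^T\zeta_j$ obeys a better bound, namely
$$
\|\nabla\zeta_j'\|_{L^p(D_j)}\le\|\mathfrak e\|_{L^p(D_j)},\qquad p=2,4.\tag{3.15}
$$
Indeed, (3.1), (3.5), (3.14) and $L\le\theta^2$ give $|\operatorname{sym}\nabla\zeta_j'|\le\mathfrak e$. By Korn's inequality (A.2), it remains to bound the mean of $\operatorname{skew}\nabla\zeta'_j$.

For a patch of the first kind, $\nabla\zeta_j'$ vanishes on a ball of radius $cL$, and the bound follows by restricting (A.2) to that ball. For a patch of the second kind, we write
$$
\nabla\zeta_j'=\nabla\varphi(x_j)^T(Q_j^T\mathsf Q-\mathrm{Id})\nabla\varphi(x_j)+O\big(L|\mathsf Q-Q_j|\big).
$$
The first term has a symmetric mean, and the second is bounded by $\mathfrak e$. This proves (3.15).

**Step 2: the strain of $\psi_j$.** We claim that, on $\omega\cap B(x_j,L)$,
$$
|E(\psi_j)-\eta_j\star E(\psi^0)|\le\theta\mathfrak e.\tag{3.16}
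$$
The function $\eta_j\star\zeta_j$ satisfies the same bounds (3.14) as $\zeta_j$. Applying (3.2) to both functions, we find that $\kappa(\psi_j)$ and $\eta_j\star\kappa(\psi^0)$ both equal $\varepsilon\,\eta_j\star\nabla^2(\zeta_j)_3+O(\theta^2\mathfrak e)$.

For the metric part, (3.3) shows that $\gamma(\psi_j)(x)-\eta_j\star\gamma(\psi^0)(x)$ equals
$$
\int\eta_j(\xi)\operatorname{sym}\Big[\big(\nabla\varphi(x)-\nabla\varphi(x+\xi)\big)^T\nabla\zeta_j(x+\xi)\Big]d\xi-\frac12\int\eta_j(\xi)\,V(\xi)^TV(\xi)\,d\xi,
$$
where $V(\xi)=\nabla\zeta_j(x+\xi)-\eta_j\star\nabla\zeta_j(x)$. The first integral is at most $R\theta^{-2}\mathfrak e\le\theta\mathfrak e$. By Poincaré's inequality on a ball of radius $c_0R/2$, the second is at most $R^2\varepsilon^{-2}\mathfrak e^2\le\theta^2\mathfrak e$. This proves (3.16).

**Step 3: gluing.** Let $h_j=\psi_j-\psi^0=Q_j(\eta_j\star\zeta_j-\zeta_j)$. Integrating (3.14) along the segments $[x,x+\xi]$, we get
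$$
|h_j|\le R\theta^{-2}\mathfrak e,\qquad|\nabla h_j|\le\theta^{-1}\mathfrak e\qquad\text{on }\omega\cap B(x_j,L).\tag{3.17}
$$
Consider also the tangential part $t_j=|\eta_j\star\zeta_j'-\zeta_j'|$ on this set. By (3.15) with $p=2$, its $L^2$ norm is at most $R\|\mathfrak e\|_{L^2(D_j)}$. By (3.15) with $p=4$ and Morrey's inequality, $t_j\le C\delta L$. Hence
$$
L^{-1}t_j\le\mathfrak r.\tag{3.18}
$$

Since $\psi^\sharp=\psi^0+\sum_j\phi_jh_j$, we have
$$
\nabla\psi^\sharp=\sum_j\phi_j\nabla\psi_j+H_1,\qquad\nabla^2\psi^\sharp=\sum_j\phi_j\nabla^2\psi_j+H_2,
$$
where $H_1=\sum_jh_j\otimes\nabla\phi_j$ and $|H_2|\le C\sum_j(L^{-1}|\nabla h_j|+L^{-2}|h_j|)$. Here and below, the sums run over the indices with $x\in B(x_j,L)$. For these indices, (3.14) and (3.17) give
$$
|H_1|+|\nabla\psi^\sharp-\nabla\psi_j|\le\theta^{-1}\mathfrak e,\qquad\varepsilon|H_2|\le\theta\mathfrak e,\qquad\varepsilon|\nabla^2\psi_j|\le C\theta^4,\qquad|\nabla\psi^\sharp-Q_j\nabla\varphi(x_j)|\le C\theta^2.\tag{3.19}
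$$
Thus $\psi^\sharp$ is an immersion, and (3.13) holds.

Expanding $a(\psi_j)$ around $\nabla\psi^\sharp$, we obtain
$$
a(\psi^\sharp)-\sum_j\phi_ja(\psi_j)=2\operatorname{sym}\big((\nabla\psi^\sharp)^TH_1\big)+O(\theta^{-2}\mathfrak e^2).
$$
The last bound in (3.19) gives $|(\nabla\psi^\sharp)^Th_j|\le t_j+C\theta^2|h_j|\le t_j+R\,\mathfrak e$. By (3.18), the right-hand side above is therefore bounded by $\mathfrak r$. Likewise, by (3.19),
$$
\varepsilon\Big|b(\psi^\sharp)-\sum_j\phi_jb(\psi_j)\Big|\le\varepsilon|H_2|+\varepsilon\sum_j\phi_j|\nabla^2\psi_j|\,|n(\psi^\sharp)-n(\psi_j)|\le\theta\mathfrak e .
$$
Hence $|E(\psi^\sharp)-\sum_j\phi_jE(\psi_j)|\le\mathfrak r$. With (3.16), this proves (3.12). In particular $|E(\psi^\sharp)|\le C\delta$, so $a(\psi^\sharp)$ satisfies the bounds required in $\mathcal A$.

**Step 4: the boundary condition.** Let $x\in\overline\omega$ be within $c_0R/4$ of $\Gamma_0$, and let $\phi_j(x)\ne0$. The patch $j$ is then of the first kind. By (B), the set $x+\operatorname{supp}\eta_j$ is at distance at least $c_0R/4$ from $\omega$, and this exceeds $C\varepsilon$ for small $\theta$. On that set, $\psi^0=\mathsf r\circ\varphi$, so $\zeta_j$ is constant and $E(\psi^0)=0$. It follows that $\psi_j(x)=\mathsf r\circ\varphi(x)$ and $\widetilde E(x)=0$. ∎

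### 3.5 Equilibrated stresses

Let $\nabla^\perp=(-\partial_2,\partial_1)$, and let $\Sigma'$ denote the in-plane $2\times2$ block of $\Sigma$. The next lemma introduces the classical stress functions of plate theory.

**Lemma 3.5.** *Let $\Sigma$ be equilibrated, and set*
$$
(N,M)(y)=\Big(\int_T\Sigma'\,dz,\ -\int_Tz\,\Sigma'\,dz\Big)-\overline\Sigma .
$$
*There are periodic potentials $p\in H^2((0,1)^2)$ and $q\in H^1((0,1)^2)^2$, with norms at most $C\|\Sigma\|_2$, such that $N=\nabla^\perp\nabla^\perp p$ and $M=\operatorname{sym}\nabla^\perp q$.*

*Proof.* Both $N$ and $M$ have zero mean. Testing (2.2) with $(g(y),0)$ gives $\operatorname{div}N=0$. Testing it with $(-z\nabla g(y),g(y))$ gives $\operatorname{div}\operatorname{div}M=0$. For $\xi\in\mathbb Z^2\setminus\{0\}$, the Fourier coefficients thus satisfy $\hat N(\xi)\xi=0$ and $\hat M(\xi)\xi\cdot\xi=0$. Hence $\hat N(\xi)$ is a multiple of $\xi^\perp\otimes\xi^\perp$, and $\hat M(\xi)=\operatorname{sym}(\xi^\perp\otimes\mu_\xi)$ with $|\mu_\xi|\le C|\hat M(\xi)|/|\xi|$. Summing the Fourier series defines $p$ and $q$. ∎

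We can now state the nonlinear counterpart of [9, Lemma 3.9].

**Lemma 3.6.** *There is a function $\mathfrak e$ such that, for every bounded equilibrated $\Sigma$ and every $x\in\omega$,*
$$
\Big|\int k(x,x')\,\Sigma(x'/\varepsilon,z):G(u)(x',z)\,dx'\,dz-\overline\Sigma\cdot\widetilde E(x)\Big|\le\theta\,\|\Sigma\|_\infty\,\mathfrak e(x).\tag{3.20}
$$

*Proof.* We may assume that $\|\Sigma\|_\infty=1$. It is enough to prove the estimate with $k(x,\cdot)$ replaced by $\varrho=\eta_j(\cdot-x)$ and $\widetilde E$ by $\eta_j\star E(\psi^0)$, for each $j$ with $\phi_j(x)\ne0$.

The weight $\varrho$ is supported in the ball $B=B(x_*,c_0R/2)\subset\hat\omega$, where $x_*=x+R\nu_j$. It satisfies $|\nabla^i\varrho|\le CR^{-2-i}$ for $i\le2$. We write $\Sigma^\varepsilon=\Sigma(\cdot/\varepsilon,z)$, and $\langle\cdot\rangle$ for the quadratic mean over $B\times T$.

**Step 1: reduction to the midsurface.** With $u^0=u_{\psi^0}$ and $v=u-u^0$, we have
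$$
G(u)=G(u^0)+\operatorname{sym}\big((\nabla^\varepsilon u^0)^T\nabla^\varepsilon v\big)+\tfrac12(\nabla^\varepsilon v)^T\nabla^\varepsilon v .
$$
By (3.6), $\varepsilon^{-1}\langle v\rangle+\langle\nabla^\varepsilon v\rangle\le\mathfrak e(x)$. The last term therefore contributes at most $\theta^4\mathfrak e(x)$ to the integral.

By Lemma 3.1 and (3.5), $\nabla^\varepsilon u^0=P_*+O(\theta^3)$ on $B\times T$, where $P_*=P(\psi^0)(x_*)$ is a constant matrix. Testing (2.2) with the periodization of the rescaled field $\varrho P_*^Tv$ gives
$$
\int\varrho\,\Sigma^\varepsilon:\nabla^\varepsilon(P_*^Tv)=-\int\Sigma^\varepsilon:\big(P_*^Tv\otimes\nabla^\varepsilon\varrho\big).
$$
The right-hand side is at most $CR^{-1}\langle v\rangle\le\theta\mathfrak e(x)$. Finally, Lemma 3.1 gives $G(u^0)=\iota E(\psi^0)+O(\theta^4\mathfrak e)$. We have thus shown that
$$
\int\varrho\,\Sigma^\varepsilon:G(u)=\overline\Sigma\cdot\int\varrho\,E(\psi^0)+\int\varrho\,(N,M)(\cdot/\varepsilon)\cdot E(\psi^0)+O(\theta\mathfrak e(x)).\tag{3.21}
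$$

**Step 2: the oscillating resultants.** Let $Q$ be a rotation nearest to the mean of $\mathsf Q$ over $B$, and let $\zeta=Q^T\psi^0-\varphi$. By (3.9) and (3.10),
$$
\sup_B|\nabla\zeta|\le C\theta^3,\qquad\theta\langle\nabla\zeta\rangle+\varepsilon\langle\nabla^2\zeta\rangle\le\mathfrak e(x).
$$
Set $E^0=(\operatorname{sym}\nabla\zeta',\varepsilon\nabla^2\zeta_3)$, with components taken at $x_*$. Lemma 3.2 and $R\le\theta^3$ give $\langle E(\psi^0)-E^0\rangle\le\theta^2\mathfrak e(x)$. In particular, $\langle E^0\rangle\le\mathfrak e(x)$.

Let $p_\varepsilon=\varepsilon^2p(\cdot/\varepsilon)$ and $q_\varepsilon=\varepsilon q(\cdot/\varepsilon)$. The field
$$
Z=\big(\nabla^\perp\nabla^\perp(\varrho\,p_\varepsilon),\ \operatorname{sym}\nabla^\perp(\varrho\,q_\varepsilon)\big)
$$
has compact support in $B$, and integration by parts gives $\int Z\cdot E^0=0$. On the other hand,
$$
|Z-\varrho\,(N,M)(\cdot/\varepsilon)|\le C\theta R^{-2}\big(|p|+|\nabla p|+|q|\big)(\cdot/\varepsilon).
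$$
Since $R\ge\varepsilon$, these periodic functions have bounded quadratic means over $B$. The second integral on the right-hand side of (3.21) is therefore at most $\theta\mathfrak e(x)$. ∎

## 4 Proof of Theorem 2.1

### 4.1 From the three-dimensional body to the surface

We may assume that $\mathcal I(u)<\infty$. We apply Section 3 with $\mathcal N=\|d(u)\|_2\le C\mathcal I(u)^{1/2}$, and take $\psi=\psi^\sharp$. Lemma 3.4 gives $\psi\in\mathcal A$ and $|E(\psi)|\le\mathfrak e$. Since $\bar u-\psi^0=\int_Tv\,dz$ and $\theta\ge\varepsilon^{1/4}$, the bounds (2.6) follow from (3.6) and (3.13). It remains to prove (2.4).

**Step 1: a pointwise inequality.** Fix $x\in\omega$, and write $E=E(\psi)(x)$. At a point $(x',z)\in\hat\omega\times T$ with $|x'-x|\le2R$, set
$$
S=\mathcal E(x,x'/\varepsilon,z)E,\qquad\Sigma=A(x,x'/\varepsilon,z)S,
$$
so that $|S|+|\Sigma|\le C|E|\le C\delta$. We claim that
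$$
w(u)\ge\Sigma:G(u)-\tfrac12\Sigma:S+c\,\Theta\big(G(u)-S\big)-C\theta|E|^2.\tag{4.1}
$$
If $x'\notin\omega$, then $w=0$ and $G=0$, and (4.1) follows from the coercivity of $A$. Let now $x'\in\omega$, and let $d_1$ be a small constant.

Suppose first that $d\le d_1$. By (2.1) and the Lipschitz continuity of $A$,
$$
w\ge\Sigma:G-\tfrac12\Sigma:S+\tfrac12A(G-S):(G-S)-C(R+|G|)|G|^2 .
$$
The last term is bounded by $C(R+d_1+\delta)|G-S|^2+C(R+\delta)|S|^2$. If $d_1$ and $\theta$ are small enough, its first part is absorbed by the third term, and (4.1) follows.

Suppose next that $d>d_1$. Then $|G|\le Cd^2$, so $\Sigma:G\le C\delta d^2$ and $\Theta(G-S)\le Cd^2$. Since $w\ge cd^2$ and $\Sigma:S\ge0$, (4.1) holds again, after decreasing $c$ and $\theta$.

**Step 2: integration in $(x',z)$.** We multiply (4.1) by $k(x,x')$ and integrate. For fixed $x$, the stress $\Sigma$ is equilibrated, with resultant $K(x)E$. Lemma 3.6 and (3.12) give
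$$
\int k\,\Sigma:G(u)=KE\cdot E+O(\mathfrak e\,\mathfrak r).
$$
Since $\|k(x,\cdot)\|_{W^{1,1}}\le C/R$, the bound (A.3) gives $\int k\,\Sigma:S=KE\cdot E+O(\theta|E|^2)$.

In the term containing $\Theta$, we restrict $x'$ to $\omega$ and replace $S$ by $\mathcal E^\varepsilon(x',z)E$. This costs a constant factor and an error $CR^2|E|^2$. We obtain
$$
\int k\,w(u)\ge\tfrac12K(x)E\cdot E+c\int_\Omega k\,\Theta\big(G(u)-\mathcal E^\varepsilon E\big)\,dx'\,dz-\mathfrak e(x)\,\mathfrak r(x).\tag{4.2}
$$

**Step 3: integration in $x$.** We integrate (4.2) over $\omega$. We have $\int\mathfrak e\,\mathfrak r\le C\theta\,\mathcal I(u)$, and $m\le1+C\theta-(1-m)_+$ by (3.11). Hence
$$
(1+C\theta)\,\mathcal I(u)\ge\mathcal J(\psi)+c\int_\Omega\int_\omega k(x,x')\,\Theta\big(G(u)-\mathcal E^\varepsilon E(\psi)(x)\big)\,dx\,dx'\,dz+\int_\Omega(1-m)_+\,w(u).
$$
By (2.1), $w(u)\ge c\,\Theta(G(u))$. Define
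$$
\mathcal SE(x')=\frac1{\max(1,m(x'))}\int_\omega k(x,x')\,E(x)\,dx .\tag{4.3}
$$
The weights $k(\cdot,x')/\max(1,m(x'))$ and $(1-m(x'))_+$ have total mass one. Jensen's inequality for $\Theta$ then yields (2.4). ∎

### 4.2 From the surface to the three-dimensional body

Let $\psi\in\mathcal A$ with $[\psi]\le\delta$, and extend $E(\psi)$ by zero. By Lemma 3.1, $[u_\psi]\le C\delta$. We apply Section 3 to $u_\psi$, with $\mathcal N=C\|E(\psi)\|_2\le C\mathcal J(\psi)^{1/2}$ and with $\delta$ replaced by $C\delta$. This changes $\theta$ by a bounded factor only. We obtain a surface $\psi^\sharp$ and a field $\widetilde E$.

**Step 1: smoothing does not increase the energy much.** For $(\gamma,\kappa)\in\mathbb E$, the stress $\iota(\gamma,12\kappa)$ is equilibrated and has resultant $(\gamma,\kappa)$. We use these stresses in Lemma 3.6, and we compute $G(u_\psi)$ by Lemma 3.1. The function $(\int k\,|E(\psi)|^2dx')^{1/2}$ is of type $\mathfrak e$, so we get
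$$
\Big|\widetilde E(x)-\int k(x,x')\,E(\psi)(x')\,dx'\Big|\le\theta\mathfrak e(x).
$$
Jensen's inequality, (3.11) and the Lipschitz continuity of $K$ then give
$$
\frac12\int_\omega K\widetilde E\cdot\widetilde E\le(1+C\theta)\,\mathcal J(\psi).\tag{4.4}
$$

**Step 2: the two-scale expansion.** With $P=P(\psi^\sharp)$, define
$$
u(x,z)=\psi^\sharp(x)+\varepsilon z\,n(\psi^\sharp)(x)+\varepsilon\,P(x)^{-T}\chi(x,x/\varepsilon,z)\widetilde E(x).
$$
This map is Lipschitz. It belongs to $\mathcal V$, because $\psi^\sharp=\mathsf r\circ\varphi$ and $\widetilde E=0$ near $\Gamma_0$.

By (3.12) and (3.13), $\varepsilon|\nabla\widetilde E|\le\theta\mathfrak e$ and $\varepsilon|\nabla P|\le C\theta^4$. The regularity of $\chi$ therefore gives
$$
\nabla^\varepsilon u=\nabla^\varepsilon u_{\psi^\sharp}+P^{-T}\nabla_{y,z}(\chi\widetilde E)+O(\theta\mathfrak e).
$$
Lemma 3.1 and (3.12) now imply
$$
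d(u)\le\mathfrak e\le C\delta,\qquad G(u)=\iota E(\psi^\sharp)+\operatorname{sym}\nabla_{y,z}(\chi\widetilde E)+O(\theta\mathfrak e)=\mathcal E^\varepsilon\widetilde E+O(\mathfrak r).
$$
The corrector term has $L^2$ norm at most $C\varepsilon\mathcal N$, and its gradient has $L^2$ norm at most $C\mathcal N$. Since the thickness average of $u_\psi$ is $\psi$, the bounds (2.6) follow from (3.6) and (3.13).

**Step 3: the energy.** By (2.1) and Step 2,
$$
\mathcal I(u)\le\frac12\int_\Omega A(x,x/\varepsilon,z)\,\mathcal E^\varepsilon\widetilde E:\mathcal E^\varepsilon\widetilde E+C\theta\mathcal N^2 .
$$
By (3.12), $\|\widetilde E\otimes\widetilde E\|_{W^{1,1}(\omega)}\le C\mathcal N^2/R$. The bound (A.3) thus allows us to replace the integral by $\int_\omega K\widetilde E\cdot\widetilde E$, with an error $C\theta\mathcal N^2$. Combining this with (4.4) gives (2.5). ∎

## 5 Proofs of the corollaries

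*Proof of Corollary 2.2.* Take a minimizing sequence for the model with the smaller infimum. By (2.3), its amplitudes are eventually bounded by $\delta=\varepsilon+C\varepsilon^{-1}\mathcal M^{1/2}$. Theorem 2.1 then bounds the other infimum by $(1+C\theta)\mathcal M$. ∎

*Proof of Corollary 2.3.* Consider either construction of Theorem 2.1, applied to a configuration of elastic energy at most $\Lambda$. By (2.6), the work of the load changes by at most $C\varepsilon^{1/4}\|f\|_2\Lambda^{1/2}\le C\Delta$. Applying (2.4) and (2.5) to the two minimizing sequences gives the first claim.

For $u$ as in the statement, (2.4) gives
$$
\mathcal J_f(\psi)+c\int_\Omega\Theta\big(G(u)-\mathcal E^\varepsilon\mathcal SE(\psi)\big)\le\mathcal I_f(u)+C\Delta\le\inf\mathcal J_f+C\Delta .
$$
Both bounds follow, since $\mathcal J_f(\psi)\ge\inf\mathcal J_f$.

Assume now that $\Gamma_0\neq\emptyset$ and $\mathsf r=\mathrm{id}$. The estimates (3.7) and (3.8) require no smallness of $u$. They show that the field $O=\sum_l\beta_lO_l$ satisfies
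$$
\|\nabla^\varepsilon u-O\,\nabla^\varepsilon\Phi\|_2+\varepsilon\|\nabla O\|_2\le C\|d(u)\|_2.
$$
Moreover, $O=\mathrm{Id}$ and $u=\Phi$ over a fixed ball of $\hat\omega\setminus\overline\omega$. Two applications of Poincaré's inequality give
$$
\|\bar u-\varphi\|_2\le C\varepsilon^{-1}\|d(u)\|_2\qquad\text{for all }u\in\mathcal V.
$$
Since $\mathcal I_f(\Phi)=0$, we can choose a minimizing sequence with $\mathcal I_f(u)\le0$. Along it, $\mathcal I(u)\le C\varepsilon^{-2}\|f\|_2^2$, so (2.3) gives $[u]\le C\varepsilon^{-2}\|f\|_2\le\delta$. In addition,
$$
\mathcal I(u)=2\mathcal I_f(u)-\mathcal I_{2f}(u)\le|\inf\mathcal I_{2f}|.
$$
The same argument applies to $\mathcal J_f$, using $u_\psi$ and Lemma 3.1. ∎

*Proof of Corollary 2.4.* Consider a sequence of configurations of either model with energies $O(e_\varepsilon)$. By (2.3), their amplitudes tend to zero. Theorem 2.1 provides configurations of the other model whose energies are at most $1+o(1)$ times larger. By (2.6), the rescaled displacements of the two sequences differ by $o(1)$ in the relevant norm. Applying this along full sequences gives the equality of the upper $\Gamma$-limits. Applying it along subsequences gives the equality of the lower ones. ∎

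## Appendix A. Classical inequalities

**Neighbourhoods.** For $x\in\overline{\hat\omega}$ and $0<\ell\le c$, there is an open set $D(x,\ell)$ with
$$
\hat\omega\cap B(x,\ell)\subset D(x,\ell)\subset\hat\omega\cap B(x,C\ell),
$$
which is the image of a square of side $\ell$ under a bi-Lipschitz map with uniformly bounded constants. Near $\partial\hat\omega$, it is obtained by flattening the boundary. The inequalities of Poincaré and Morrey hold on these sets with uniform rescaled constants.

**Geometric rigidity** [11, Theorem 3.1]. Let $U\subset\mathbb R^3$ be a bounded Lipschitz domain. For every $v\in H^1(U)^3$, there is $Q\in SO(3)$ such that
$$
\|\nabla v-Q\|_{L^2(U)}\le C\,\|\operatorname{dist}(\nabla v,SO(3))\|_{L^2(U)}.\tag{A.1}
$$
The constant is invariant under dilations, and is uniform over families of uniformly bi-Lipschitz equivalent domains (see also [12]).

**Korn's inequality** [25]. Let $1<p<\infty$ and $D=D(x,\ell)$. For every $v\in W^{1,p}(D)^2$,
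$$
\Big\|\nabla v-\frac1{|D|}\int_D\operatorname{skew}\nabla v\Big\|_{L^p(D)}\le C_p\,\|\operatorname{sym}\nabla v\|_{L^p(D)}.\tag{A.2}
$$
The constant does not depend on $x$ or $\ell$, because these sets are John domains with a uniform constant.

**Oscillating integrals.** Let $U=\omega$ or $U=\mathbb R^2$. Let $h(x,y)$ be bounded, Lipschitz in $x$, and periodic with zero mean in $y$. Then
$$
\Big|\int_Uh(x,x/\varepsilon)\,g(x)\,dx\Big|\le C_h\,\varepsilon\,\|g\|_{W^{1,1}(U)},\tag{A.3}
$$
where $C_h$ is proportional to the sum of the supremum of $|h|$ and its Lipschitz constant in $x$. To see this, consider the squares of the lattice $\varepsilon\mathbb Z^2$ that are contained in $U$. On each of them, freeze the first argument of $h$, subtract the mean of $g$, and use Poincaré's inequality. The rest of $U$ lies within $2\varepsilon$ of the boundary, where the trace inequality gives $\int|g|\le C\varepsilon\|g\|_{W^{1,1}(U)}$.
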